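\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

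\title{Quiver varieties as open subsets of Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A quiver determines a holomorphic symplectic surface, obtained by plumbing cotangent bundles of curves.
We show that Nakajima's quiver variety, for any quiver and any framing, is diffeomorphic to an open subset
of a Hilbert scheme of points on a deformation of this surface.
Under these embeddings Nakajima's Kac-Moody action is the restriction of the Frenkel-Kac construction.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper compares two geometric constructions of representations of infinite dimensional Lie algebras.

\medskip

Every integrable highest weight representation of a symmetric Kac-Moody algebra is realized
on the homology of quiver varieties $\M(v,w)$ (\cite{N1}, \cite{N2}).
The homology of the Hilbert schemes of points on a surface is a Fock space (\cite{N3}, \cite{G}).
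When the surface contains $(-2)$-curves, the \textbf{Frenkel-Kac construction} produces
a representation of a Kac-Moody algebra from this Fock space (\cite{FK}, \cite{F}, \cite{G}).

For an affine quiver at level $1$ the quiver varieties are diffeomorphic to Hilbert schemes of points on an ALE space.
Nagao \cite{Ng} proved in type $A$ that this diffeomorphism identifies the two representations.
One might expect such a comparison to be special to affine type and level $1$.
Our purpose is to establish it for every quiver and every highest weight.

\medskip

To a quiver, with loops and multiple edges allowed, we attach a family $S_\lambda$ of holomorphic symplectic surfaces.
It does not depend on $v$ or $w$. Let $2n$ be the dimension of $\M(v,w)$. We prove the following.
\begin{enumerate}
\item[(A)] For suitable small $\lambda$, the variety $\M(v,w)$ is diffeomorphic to an open subset of $S_\lambda^{[n]}$.
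This comes from holomorphic symplectic open embeddings of arbitrarily large relatively compact domains
in the generic affine deformation of $\M(v,w)$ (Theorem \ref{embedding}).
\item[(B)] The restriction $H^*(S_\lambda^{[n]},\Z)\to H^*(\M(v,w),\Z)$ is surjective (Corollary \ref{embedding}).
\item[(C)] In every homological degree, the embeddings carry Nakajima's Hecke operators
to the Frenkel-Kac vertex operators (Theorem \ref{main}).
\end{enumerate}
For example, $T^*\mathrm{Gr}(k,r)$ lies in a Hilbert scheme of $k(r-k)$ points on a deformation of $T^*\CP^1$.
The moduli space of framed sheaves on $\CP^2$ of rank $r$ with $c_2=k$ lies in a Hilbert scheme of $rk$ points
on a deformed cotangent bundle of an elliptic curve.
Our surfaces are analytic and noncompact, so Hilbert scheme means Douady space.
We do not claim that the whole affine deformation embeds holomorphically.
For an affine quiver our surface has one more curve than the ALE space of \cite{Ng}.

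\medskip

The method is as follows.
The surface $S_0$ contains a curve $C_i$ for each vertex.
We choose a line bundle $N_i$ on $C_i$ with $h^0=0$ and $h^1=w_i$.
Thus the framing is recorded by degrees, whereas in the ADHM description it is recorded by the rank.
The sheaf $\OO\oplus\bigoplus V_i\otimes N_i$ has rank $1$, and its deformations on $S_\lambda$ are governed
by the moment map equation $\mu=\lambda$.
For generic $\lambda$ there is no compact curve in $S_\lambda$, so the deformed sheaves are twisted ideal sheaves of points.
For (C) we show that both kinds of operators act on tautological classes by the same residue formula.

The closest earlier result to (A) is Manolescu's embedding of two-row nilpotent slices into Hilbert schemes
of Milnor fibres of type $A$ (\cite{M}).
Arbarello and Sacc\`a \cite{AS} found quiver varieties as local models for moduli of one-dimensional sheaves on K3 surfaces.
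Nodal curves and plumbings are related to quiver varieties in \cite{BK} through microlocal sheaves,
and in \cite{HLT} through Floer theory.
Besides \cite{Ng}, results in the direction of (C) are found in \cite[Chapter 9]{N4},
in \cite{CL} for ALE spaces and in \cite{D} for K3 surfaces.
We use Kuranishi's method and the Atiyah-Bott interpretation of curvature as a moment map.
Residue formulas for Hecke correspondences are standard (see \cite{Ne}),
and our fixed point computation on $T^*\CP^1$ is modelled on \cite{Ng}.

\medskip

In \S\ref{pre} we fix notation and construct the surfaces.
In \S\ref{FK} we prove the residue formula for the Frenkel-Kac operators.
In \S\ref{quiver} we construct the embedding.
These are combined in \S\ref{rep}.

\section{Preliminaries}\label{pre}

Homology has complex coefficients unless stated otherwise.

\subsection{Notations for quiver varieties}

\subsubsection{}
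Fix a finite connected quiver with vertex set $I$ and $g_i$ loops at $i$.
Put $c_{ii}=2-2g_i$, and for $i\ne j$ let $-c_{ij}$ be the number of edges joining $i$ and $j$.
For $v,w\in\Z^I$ we set
\[
n(v,w)=\sum_i v_iw_i-\frac12\sum_{i,j}c_{ij}v_iv_j,\qquad u_i=w_i-\sum_jc_{ij}v_j .
\]
Let $V$, $W$ be $I$-graded vector spaces of dimensions $v$, $w$. The group $G=\prod\mathrm{GL}(V_i)$ acts on
\[
\bM=\bigoplus_{h}\Hom(V_{\mathrm{out}(h)},V_{\mathrm{in}(h)})\oplus\bigoplus_i\bigl(\Hom(W_i,V_i)\oplus\Hom(V_i,W_i)\bigr),
\]
where $h$ runs over the arrows of the double quiver. Let $\mu$ be the usual quadratic moment map.
The \textbf{quiver variety} $\M(v,w)$ is the quotient by $G$ of the set of points of $\mu^{-1}(0)$
at which the image of $W$ generates $V$.
It is empty or smooth of dimension $2n(v,w)$. We write $\V_i$ for its tautological bundles.

\subsubsection{}\label{affine}
Fix $\zeta\in\C^I$ with coordinates linearly independent over $\mathbb{Q}$.
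Regard a point of $\bM$ as a representation on $\C\oplus V$ of the quiver with an extra vertex $\infty$.
Every point of $\mu^{-1}(\zeta)$ is then simple: taking traces, a subrepresentation or quotient
vanishing at $\infty$ has dimension vector orthogonal to $\zeta$.
Hence $\M^\zeta(v,w)=\mu^{-1}(\zeta)/G$ is a smooth affine variety.
It is diffeomorphic to $\M(v,w)$, compatibly with the $\V_i$ (\cite[\S4]{N1}, \cite{Ba}).

The fixed subspace $\bM^G$ consists of scalars on the loops. Translation by $\bM^G$ does not change $\mu$.

\subsection{The surfaces}

\subsubsection{}
Take a compact Riemann surface $C_i$ of genus $g_i$ for each $i$.
Choose coordinate discs $\{|z|<2\}$ in $C_i$ with disjoint closures:
one for each edge joining $i$ to another vertex, and one more, called $\Delta_i$.
Choose a metric with $|dz|=1$ on these discs, and let $y$ be the fibre coordinate of $T^*C_i$ over them.

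For each edge between distinct vertices, glue the open unit disc bundles in the two cotangent bundles
along the bidiscs $\{|z|,|y|<1\}$ by $(z',y')=(y,-z)$.
We get a complex surface $S$ with symplectic form $\sigma=dz\wedge dy$.
It retracts onto $C=\bigcup C_i$, and $C_i\cdot C_j=-c_{ij}$.

For $v\in\Z^I$ put $D_v=\sum v_iC_i$.
Given $w\in\Z_{\ge0}^I$, choose line bundles $N_i$ on $C_i$ of degree $g_i-1-w_i$ without sections, so that $h^1(N_i)=w_i$.
We regard $N_i$ as a sheaf on $S$.
Represent it by a divisor away from the chosen discs. The corresponding fibres define a line bundle $L_i$ on $S$ extending $N_i$.

\subsubsection{}\label{nocurve}
Take a smooth function $\beta_i$ with compact support in $\Delta_i$ and $\int\beta_i\,d\bar z\wedge dz=1$.
For $\lambda\in\C^I$ let $S_\lambda$ be $S$ with the complex structure given by
\[
\db_\lambda=\db+\sum_i\lambda_i\beta_i\,d\bar z\wedge\partial_y .
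\]
Over $\Delta_i$ it has holomorphic coordinates $z$ and $y-\lambda_i b(z)$, where $\partial_{\bar z}b=\beta_i$.
Its symplectic form is $\sigma_\lambda=\sigma+\sum\lambda_i\beta_i\,d\bar z\wedge dz$.
As usual we identify its Dolbeault complex with $(A^{0,*}(S),\db_\lambda)$.

\begin{lem}
If the $\lambda_i$ are linearly independent over $\mathbb{Q}$, then $S_\lambda$ contains no compact curve.
\end{lem}
\begin{proof}
Let $\Sigma$ be such a curve. Since $\int_\Sigma\sigma_\lambda=0$ and $\int_{C_i}\sigma_\lambda=\lambda_i$, we have $[\Sigma]=0$.
The cotangent fibres outside the bidiscs are closed holomorphic discs in $S_\lambda$.
By positivity of intersections $\Sigma$ misses all of them.
So it lies in the bidiscs, which is impossible.
\end{proof}

\subsection{Notations for tautological classes}\label{taut}

Let $F$ be a topological $K$-class on $X\times S$ with support proper over $X$.
For $d\ge0$ and $\eta\in H^*(S)$ we set
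\[
\kappa_d(\eta)(F)=\int_S\ch_{d+1}(F)\,\eta\in H^*(X).
\]
Thus any polynomial $\phi$ in the symbols $\kappa_d(\eta)$ gives a class $\phi(F)$.
We write $\phi(F\pm e^zN_i)$ for the polynomial in $z$ obtained by replacing $\ch(F)$ by $\ch(F)\pm e^z\ch(N_i)$.

Let $\chi(N_i,F)$ be the pushforward of $N_i^\vee\otimes F$ to $X$, and put $\CC_i(F)=w_i-\chi(N_i,F)$.
For a $K$-class $\CC$ of rank $r$ we set $c_z(\CC)=\sum_kc_k(\CC)z^{r-k}$.
The coefficient of $z^{-1}$ is denoted by $\Res_z$.

Let $\ZZ\subset S_\lambda^{[n]}\times S_\lambda$ be the universal subscheme.
Regarding $\OO(D_v)$ as a topological line bundle trivialized off $C$, we set
\[
F_v=\mathcal{I}_\ZZ(D_v)-\OO=\bigl(\OO(D_v)-\OO\bigr)-\OO_\ZZ(D_v).
\]
The class $\CC_i(F_v)$ has rank $u_i$.

\section{Frenkel-Kac construction}\label{FK}

In this section we recall the Frenkel-Kac operators on the homology of the Hilbert schemes.
We show that tautological classes separate homology classes (Proposition \ref{separate}),
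and we compute the operators against them (Theorem \ref{residue}).

\subsection{Fock space and vertex operators}

\subsubsection{}\label{fock}
Let $X$ be a complex surface. For $m_1+\dots+m_l=n$ with $m_a>0$, let $B_m\subset X^l\times X^{[n]}$ be the set
of $(x,Z)$ such that the cycle of $Z$ is $\sum m_ax_a$.
It has dimension $n+l$ and is proper over $X^l$.
As a correspondence it sends $\gamma_1\times\dots\times\gamma_l\in H_*(X^l)$ to a class
\[
\p_{-m_1}(\gamma_1)\cdots\p_{-m_l}(\gamma_l)\in H_*(X^{[n]}).
\]
These classes identify $\F(X)=\bigoplus_nH_*(X^{[n]})$ with the free supercommutative algebra on $\bigoplus_{m>0}H_*(X)$.
This is due to \cite{N3} and \cite{G}, and to \cite{dCM} for analytic surfaces.

We use it to identify $\F(S_\lambda)$ with $\F(S)$.
The cycles $B_m$ and the subschemes $\ZZ$ form families over $\C^I$,
so the identification preserves the pairings with all $\phi(F_v)$.

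\subsubsection{}\label{operators}
For $m>0$ let $\alpha_i(-m)$ be multiplication by $\p_{-m}([C_i])$.
Let $\alpha_i(m)$ be the derivation sending $\p_{-k}(\gamma)$ to $-m\delta_{mk}\,(C_i\cdot\gamma)$,
where the intersection number is zero unless $\gamma\in H_2(S)$.
These are Nakajima's Heisenberg operators, normalized by $[\alpha_i(m),\alpha_j(-m)]=mc_{ij}$. Set
\[
\Gamma_i^\pm(z)=\exp\Bigl(\pm\sum_{m>0}\frac{z^m}{m}\alpha_i(-m)\Bigr)\exp\Bigl(\mp\sum_{m>0}\frac{z^{-m}}{m}\alpha_i(m)\Bigr)
=\sum_k\Gamma^\pm_{i,k}z^k .
\]
Let $\mathbb{V}_w=\bigoplus_{v\in\Z^I}\F(S)\otimes[v]$.
For a vertex $i$ without loops put $\varepsilon_i(v)=(-1)^{v_i+\sum_{i\to j}v_j}$, and define
\begin{align*}
e_i(a\otimes[v])&=-\varepsilon_i(v)\,\Gamma^+_{i,-u_i-1}a\otimes[v-\mathbf{e}_i],\\
f_i(a\otimes[v])&=\varepsilon_i(v)\,\Gamma^-_{i,u_i-1}a\otimes[v+\mathbf{e}_i],\qquad h_i=u_i .
\end{align*}
Here $\mathbf{e}_i$ is the $i$-th coordinate vector.
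These are the Frenkel-Kac operators.
For a quiver without loops they define a representation of the derived Kac-Moody algebra of $(c_{ij})$ (\cite{FK}, \cite{F}).

\subsection{Boson-fermion correspondence}\label{bf}

Let $\Lambda$ be the ring of symmetric functions.
Define $\Gamma^\pm(z)$ on $\Lambda$ as above, with $p_m$ and $m\,\partial/\partial p_m$ in place of $\alpha_i(-m)$ and $\alpha_i(m)$.
A Young diagram $Y$ and a charge $l\in\Z$ determine a Maya diagram $M=\{k_1>k_2>\cdots\}$ by $k_j=l+Y_j-j$.
Write the Schur function $s_Y$ as $s_M=k_1\wedge k_2\wedge\cdots$. By \cite[Theorem 14.10]{K},
\begin{equation}\label{eq:bf}
\Gamma^+(z)s_M=\sum_kz^{k-l}\,k\wedge s_M,\qquad
\Gamma^-(z)s_M=\sum_j(-1)^{j-1}z^{l-1-k_j}s_{M\setminus k_j}.
\end{equation}
The product $\mathrm{hk}(Y)$ of the hook lengths satisfies, for $r\gg0$,
\begin{equation}\label{eq:hook}
\mathrm{hk}(Y)^{-1}=\prod_{k>k'\ge-r}(k-k')\Big/\prod_{k\ge-r}(k+r)!\qquad(k,k'\in M).
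\end{equation}

Let $\C^*$ act on $\C^2$ with weights $(1,-1)$, and set the equivariant parameter equal to $1$.
The equivariant version of $\F(\C^2)$ is then $\Lambda$, with $\p_{-m}([0])=p_m$.
The fixed point $Z_Y$, for which the weights of $\OO_{Z_Y}$ are the contents of $Y$,
has class $\mathrm{hk}(Y)\,s_Y$ (\cite{V}; see \cite{QW} for several fixed points).

Let $\mathrm{Hilb}_0^m$ be the punctual Hilbert scheme and $\OO^{[m]}$ its tautological bundle.
From $p_m=\sum_r(-1)^rs_{(m-r,1^r)}$ we obtain
\begin{equation}\label{eq:punctual}
(m-1)!\int_{\mathrm{Hilb}^m_0}\ch_{m-1}(\OO^{[m]})
=\sum_{j,r=0}^{m-1}\frac{(-1)^r(j-r)^{m-1}}{m\,r!\,(m-1-r)!}=1 .
\end{equation}

\subsection{Residue formula for Frenkel-Kac construction}

\subsubsection{}\label{separate}
For projective surfaces the following is a result of \cite{LQW}. We give a proof which applies to $S$.

\begin{prop}
Fix $v$ and $n$. If $a\in H_*(S^{[n]})$ pairs to zero with every $\phi(F_v)$, then $a=0$.
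\end{prop}
\begin{proof}
The classes $\phi(F_v)$ and the classes $\phi(\OO_\ZZ)$ form the same subring, so we use the latter.
We say $\kappa_d$ and $\p_{-d}$ have weight $d-1$.
Let us pair $\prod_{j=1}^k\kappa_{d_j}(\eta_j)$ with $\prod_{a=1}^l\p_{-m_a}(\gamma_a)$.

The class $\prod_j\ch_{d_j+1}(\OO_\ZZ)$ on $S^{[n]}\times S^k$ is supported where all $y_j\in Z$.
Cap it with $[B_m\times S^k]$ and push forward to $S^l\times S^k$.
We get a Borel-Moore class of complex dimension
\[
2l+\sum(m_a-1)-\sum(d_j-1)
\]
on the union of the graphs $\{y_j=x_{f(j)}\}$, where $f\colon\{1,\dots,k\}\to\{1,\dots,l\}$.
These have dimension $2l$.
Hence the pairing vanishes if the $\kappa$-monomial has the smaller weight.
If the weights agree, the class is a combination of the graphs.
Its coefficients can be read where the $x_a$ are distinct, by Riemann-Roch on $\C^2$. The pairing is
\[
\sum_f\pm\prod_a\Bigl\langle\prod_{f(j)=a}\eta_j,\gamma_a\Bigr\rangle
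\int_{\mathrm{Hilb}^{m_a}_0}\prod_{f(j)=a}\ch_{d_j-1}(\OO^{[m_a]}).
\]

Choose dual homogeneous bases $\{\gamma\}$, $\{\gamma^*\}$, and call a factor essential if it is not $\p_{-1}([\mathrm{pt}])$.
To a basis monomial of $H_*(S^{[n]})$ attach the product of $\kappa_{m_a}(\gamma_a^*)$ over its essential factors.
In a nonzero term above, the image of $f$ contains all essential factors.
So $k$ is at least their number.
If $k$ equals their number, the two monomials are attached to each other, and the pairing is nonzero by \eqref{eq:punctual}.
Ordered by weight and then by the number of essential factors, the matrix of pairings is triangular and invertible.
\end{proof}

\subsubsection{}\label{residue}
\begin{thm}
Let $i$ be a vertex without loops. For $a\in\F(S)$, $v\in\Z^I$ and every $\phi$,
\[
\bigl\langle\phi(F_{v\mp\mathbf{e}_i}),\ \Gamma^\pm_{i,\mp u_i-1}\,a\bigr\rangle
=\Res_z\bigl\langle\phi(F_v\mp e^zN_i)\,c_z(\CC_i(F_v))^{\pm1},\ a\bigr\rangle .
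\]
\end{thm}
\begin{proof}
\emph{Reduction to $T^*\CP^1$.}
Let $U_1$ be a thin tubular neighbourhood of $C_i$ and $U_2$ the complement of its closure.
Their common boundary $\mathbb{RP}^3$ is a rational homology sphere, so $H_*(U_1)$ and $H_*(U_2)$ span $H_*(S)$.
Hence we may assume that $a=a_1\times a_2$ comes from $U_1^{[n_1]}\times U_2^{[n_2]}$.

The operators $\Gamma_i^\pm$ act on $a_1$ only.
The second factor contributes a summand to $F_v$ which is supported away from $C_i$.
This summand is unchanged by $v\mapsto v\pm\mathbf{e}_i$ and does not enter $\CC_i$.
As $\phi$ is arbitrary, we may discard it, add a constant class to $F_v$,
and tensor all sheaves with a topological line bundle on $U_1$.
We are reduced to $T^*\CP^1$, with $N=\OO_{\CP^1}(-1)$, a line bundle $L$ of degree $u=u_i$, and
\[
E=\mathcal{I}_\ZZ\otimes L,\qquad F=E-L,\qquad \CC=-\chi(N,E).
\]

\emph{Localization.}
Let $\C^*$ rotate $\CP^1$, with tangent weights $1$ and $-1$ at the fixed points $o_1$ and $o_2$.
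Let $q$ be its basic character.
All classes lift equivariantly, so it suffices to prove the equivariant identity.
We set the equivariant parameter to $1$ and take for $a$ a fixed point $Z=(Y^1,Y^2)$.
We have $[\CP^1]=[o_1]-[o_2]$ and $[o_b]\cdot[o_b]=-1$.
So the Fock space is $\Lambda\otimes\Lambda$ and $\Gamma_i^\pm=\Gamma^\pm\otimes\Gamma^\mp$.

Let $l_b$ be the weight of $L$ at $o_b$, so that $l_1-l_2=u$.
Let $M_b$ be the Maya diagram of $(Y^b,l_b)$.
Linearize $N$ with weights $0$ and $1$ at $o_1$ and $o_2$. Then the derived fibres are
\[
E|_{o_b}=(q-1)\sum_{k\in M_b}q^k,\qquad N|_{o_1}=1-q,\qquad N|_{o_2}=q-1,
\]
and the localization formula gives $\CC=\sum_{M_1}q^k-\sum_{M_2}q^k$.
For $k\in M_1\setminus M_2$ let $Z_k$ be the fixed point obtained by moving $k$ from $M_1$ to $M_2$.
The formulas show that $E+q^kN=\mathcal{I}_{Z_k}\otimes L\otimes\OO(\CP^1)$.

By \eqref{eq:bf} and \eqref{eq:hook} we have
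\[
\Gamma^-_{i,u-1}[Z]=\sum_{k\in M_1\setminus M_2}
\frac{\prod_{k'\in M_2\setminus M_1}(k-k')}{\prod_{k'\in M_1\setminus M_2,\ k'\ne k}(k-k')}\,[Z_k].
\]
Indeed the factorials cancel, and the fermionic signs are the signs of reordering the two Vandermonde products.
The coefficient of $[Z_k]$ is the residue of $c_z(\CC)^{-1}$ at $z=k$, and these simple poles are its only poles.
This proves the formula for $\Gamma^-$. Exchanging $M_1$ and $M_2$ proves it for $\Gamma^+$.
\end{proof}

\section{Quiver varieties and Hilbert schemes}\label{quiver}

In this section we construct the embedding (Theorem \ref{embedding}).
We deform a resolution of $\OO\oplus\bigoplus V_i\otimes N_i$ as a $\db$-superconnection in the sense of \cite{Bl}.
The curvature is scalar when the moment map equation holds.
The degeneracy locus of the deformed differential is then a finite subscheme of $S_\lambda$.
All brackets are supercommutators.

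\subsection{The deformation complex}

\subsubsection{}\label{complex}
Let $P_i=[L_i(-C_i)\xrightarrow{s_i}L_i]$ be the resolution of $N_i$ in degrees $-1,0$. We set
\[
P_\infty=\OO,\qquad P=P_\infty\oplus\bigoplus_iV_i\otimes P_i,
\]
with differential $\delta$. It has rank $1$ and determinant $\OO(D_v)$.

Choose compact sets $C\subset K_0\subset K_1\subset K$, each in the interior of the next, with $K$ a smoothly bounded domain.
Let $\rho$ be a smooth function which is $0$ near $C$ and $1$ outside $K_0$.
Over $\Delta_i$ choose holomorphic frames in which $s_i=y$ and $s_j=1$ for $j\ne i$.
In these frames let $\nu_i=\beta_i\,d\bar z\wedge\partial_y$,
except that on $L_i(-C_i)$ we replace $\partial_y$ by $\partial_y+\rho/y$. Then
\[
\A_\lambda=\db+\delta+\sum_i\lambda_i\nu_i
\]
is a $\db_\lambda$-superconnection, and $\A_\lambda^2=\sum\lambda_i\gamma_i$.
Here $\gamma_i=[\db+\delta,\nu_i]$ acts on the factor $P_i$ only.
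Its components are $\pm(1-\rho)\beta_i\,d\bar z$, from $L_i(-C_i)$ to $L_i$,
and $\db(\rho/y)\wedge\beta_i\,d\bar z$ on $L_i(-C_i)$.
So it is supported in $K_0$.
By Cauchy's formula there is a constant $c\ne0$ such that $\Tr x=c\int_K\str(x)\wedge\sigma$ satisfies
\begin{equation}\label{eq:gamma}
\Tr(\xi\gamma_i)=-\tr\xi_i\qquad\Bigl(\xi\in\bigoplus_j\End V_j\Bigr).
\end{equation}
By Stokes' theorem $\Tr[\A_\lambda,x]=0$ when $x$ is supported in $K_1$.

\subsubsection{}\label{homotopy}
Let $\fa$ be the algebra of $\End(P)$-valued $(0,*)$-forms on $K$, graded by total degree.
For an integer $s\ge10$ we complete it by using the Sobolev norm $W^{s-q}$ on $(0,q)$-forms.
The product, the differential $d=[\A_0,\cdot\,]$ and the operators $[\nu_i,\cdot\,]$ are bounded in this norm $\|\cdot\|_s$.

Let $x_\infty$ be the $\End(P_\infty)$-entry of $x\in\fa$.
The condition $x_\infty=0$ defines a subcomplex $\fb$. Let $x_\fb\in\fb$ be obtained from $x$ by erasing this entry.
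The algebra $R=\C\times\prod\End V_i$ lies in $\fa$ and commutes with $\A_\lambda$.
We regard $G$ as the group of units of $R$ with first component $1$.

\begin{lem}
There are $R$-bimodule maps $\pi,h\colon\fb\to\fb$ of degrees $0,-1$, bounded for every $s$, with the following properties.
\begin{enumerate}
\item[(i)] $dh+hd=1-\pi$ and $d\pi=\pi d=h^2=h\pi=\pi h=0$.
\item[(ii)] The image of $\pi$ is $H^0\oplus H^1\oplus H^2$, where $H^0=\bigoplus\End V_i$, and $\Tr$ pairs $H^0$ and $H^2$ perfectly.
There is a bimodule isomorphism $H^1\simeq\bM$ under which $\Tr(\xi t^2)=\tr(\xi\mu(t))$ for $\xi\in H^0$.
\item[(iii)] Elements of $H^1$ are supported in $K_1$. If $x\in\fb^2$ is supported in $K_1$, so is $hx$.
\end{enumerate}
\end{lem}
\begin{proof}
We work with each block $\Hom(P_i,P_j)$, $(i,j)\ne(\infty,\infty)$, and tensor with the multiplicity spaces.
Off $C$ the block has a holomorphic contraction $k$, given by $s_j^{-1}$ or $s_i^{-1}$.
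The chain map $T_0=1-[d,\rho k]$ takes values supported in $K_0$.
Hence smooth forms on $K$, smooth forms on $S$ and compactly supported forms have the same cohomology.
It is the $\Ext$ group of the corresponding sheaves, and Serre duality applies to it.

The groups $\Ext^*(N_i,N_i)$ have dimensions $1,2g_i,1$. All the others lie in degree $1$, with
\[
\dim\Ext^1(N_i,N_j)=-c_{ij},\qquad\dim\Ext^1(\OO,N_i)=\dim\Ext^1(N_i,\OO)=w_i .
\]
Choosing Serre dual bases, and symplectic bases of $\Ext^1(N_i,N_i)$, gives the assertions of (ii) on cohomology.

Let $\Pi$ be a pseudodifferential operator of order $-1$, lowering the form degree by one,
whose principal symbol is the standard contraction of the symbol of $\db$.
Take its kernel so near the diagonal that it carries supports in $K_0$ into $K_1$.
Then $1-[\db,\Pi]$ has order $-1$ and $[\delta,\Pi]$ has order $-2$. So
\[
T=(1-[d,\Pi])T_0=1-[d,\rho k+\Pi T_0]
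\]
is bounded from $\|\cdot\|_s$ to $\|\cdot\|_{s+1}$, hence compact, and its values are supported in $K_1$.

By Riesz theory the complex is the sum of the generalized kernel of $1-T$ and a subcomplex on which $1-T$ is invertible.
The former is finite dimensional, smooth and supported in $K_1$, and we retract it onto its cohomology.
The latter is contracted by $(\rho k+\Pi T_0)(1-T)^{-1}$ followed by the projection.
These operators are compatible for different $s$.
They preserve supports in $K_1$, since $(1-T)^{-1}=1+T(1-T)^{-1}$.
In degree $0$ replace the representatives by the constant endomorphisms. This changes $h$ only on $\fb^0$.
Finally replace $h$ by $(1-\pi)h(1-\pi)$, and then by $hdh$.
\end{proof}

\subsection{The moment map equation}\label{kuranishi}

We put $x^\circ=x-\str(x)\cdot1$. Since $P$ has rank $1$, this is the traceless part of $x$. In this subsection $s=20$.

\begin{prop}
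There are a ball $B\subset\bM$ around $0$ and a holomorphic $G$-equivariant map $X(t,\lambda)\in\fb^1$,
defined for $t\in G\cdot B$ and small $\lambda$, with values supported in $K_1$ and $X(0,0)=0$, such that
\begin{enumerate}
\item[(i)] if $\mu(t)=\lambda$, then $(\A_\lambda+X(t,\lambda))^2$ is a scalar $(0,2)$-form,
\item[(ii)] $\psi_\lambda(t)=\pi X(t,\lambda)$ is injective on $B$, we have $\psi_\lambda(0)=0$,
and the derivative of $\psi_0$ at $0$ is the identity modulo $\bM^G$,
\item[(iii)] $X(\cdot,\lambda)$ pulls back the two-form $\Tr(x_1^\circ x_2^\circ)$ to the symplectic form of $\bM$.
\end{enumerate}
\end{prop}
\begin{proof}
For $x\in\fb^1$ let $\RR(x)\in\fb^2$ be $(\A_\lambda+x)^2$ minus the scalar given by its $\infty$-entry.
For small $t\in H^1$ and $\lambda$, the equation
\[
x=t-h(\RR(x)-dx)
\]
has a unique small solution $x(t,\lambda)$, obtained by iteration.
It is holomorphic, supported in $K_1$, and equivariant for the maximal compact subgroup of $G$.
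By Lemma \ref{homotopy} (i) it satisfies $\pi x=t$, $hx=0$ and $h\RR=0$.

Thus $\RR=\pi\RR+hd\RR$.
The Bianchi identity $[\A_\lambda+x,\RR]=0$ gives $\|d\RR\|=o(1)\|\RR\|$ as $(t,\lambda)\to0$.
Since $H^2$ is dual to $H^0$, it follows that $\RR=0$ as soon as $\Tr(\xi\RR)=0$ for all $\xi\in H^0$.
Using $\str\xi=0$, Stokes' theorem and \eqref{eq:gamma}, we find
\begin{equation}\label{eq:moment}
\Tr(\xi\RR)=\Tr(\xi x^2)-\sum_i\lambda_i\tr\xi_i .
\end{equation}

The constant two-form $\Tr(x_1^\circ x_2^\circ)$ on $\fb^1$ has moment map $\frac12\Tr([\xi,x]x)=\Tr(\xi x^2)$.
Let $\omega_\lambda$ be its pullback by $t\mapsto x(t,\lambda)$.
It is closed and invariant.
Its moment map vanishes at $t=0$, since $x(0,\lambda)$ is invariant.
At $(t,\lambda)=(0,0)$ it is nondegenerate by Serre duality,
because $x\mapsto x^\circ$ identifies $\fb$ with the traceless part of $\fa$.
There it agrees with the form $\Tr(t_1t_2)$ of $\bM$ on the invariant complement of $\bM^G$,
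since $\str$ vanishes on that complement.

Moser's proof of Darboux's theorem is equivariant and holomorphic in parameters.
Combined with a linear change of $\bM^G$, it gives equivariant maps $\psi_\lambda$ as in (ii)
which pull back $\omega_\lambda$ to the form of $\bM$.
The moment maps then correspond, as both vanish at $0$.
Put $X(t,\lambda)=x(\psi_\lambda(t),\lambda)$. Now \eqref{eq:moment} reads $\Tr(\xi\RR)=\tr\xi(\mu(t)-\lambda)$, which proves (i).
The homogeneous terms of $X$ in $t$ are $G$-equivariant polynomials, so their sum converges on $G\cdot B$.
\end{proof}

\subsection{Degeneracy loci}

Let $U\subset\M^\zeta(v,w)$ be a relatively compact open set.
Choose a compact subset of $\mu^{-1}(\zeta)$ whose image contains $U$.
For small $\tau>0$ we put $\lambda=\tau^2\zeta$, and attach to a point $t$ over $U$ the element $x=X(\tau t,\lambda)$.
Let $x^{(0)}$ be its component of form degree $0$.

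\subsubsection{}\label{map}
\begin{prop}
The degeneracy loci of $\delta+x^{(0)}\colon P^{-1}\to P^0$ define a holomorphic map
$\Phi\colon U\to S_\lambda^{[n]}$, where $n=n(v,w)$. Moreover
\[
(\Phi\times\mathrm{id})^*F_v=\sum_j\V_j\boxtimes N_j .
\]
\end{prop}
\begin{proof}
The operator induced by $\A_\lambda+x$ on $\det P$ has curvature $\str(\A_\lambda+x)^2$.
So the induced superconnection $\mathbb{B}$ on $P\otimes(\det P)^{-1}$ is flat.
It is the sum of $x^\circ$ and a fixed operator, and its determinant is trivial.

Locally $\mathbb{B}$ is gauge equivalent to the Dolbeault operator of a holomorphic complex.
To see this, take holomorphic coordinates $z_1,z_2$ on $S_\lambda$, and let $b$ be the coefficient of $d\bar z_1$ in $\mathbb{B}-\db_\lambda$.
Solve $\partial_{\bar z_1}g=-bg$ for an invertible $g$ of total degree $0$, by the Cauchy integral on a small disc.
After conjugation by $g$ there is no $d\bar z_1$ in the coefficients, and flatness makes them holomorphic in $z_1$.
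Repeat this with $z_2$.
The construction is holomorphic in $t$.
Since $x$ is of class $C^{15}$, the gauge transformation is of class $C^{14}$.

The differential has become a holomorphic matrix of size $(|v|+1)\times|v|$, where $|v|=\sum v_i$.
Its cokernel is the cohomology sheaf of $\mathbb{B}$ in degree $0$.
So its maximal minors define a global analytic subspace, which descends to $\ZZ_U\subset U\times S_\lambda$.
The fibres of $\ZZ_U$ lie in $K_1$, so they are finite by Lemma \ref{nocurve}.
By the Hilbert-Burch theorem $\ZZ_U$ is Cohen-Macaulay of codimension $2$, hence flat over $U$.
In the local holomorphic gauges it is resolved by
\begin{equation}\label{eq:HB}
0\to P^{-1}(-D_v)\xrightarrow{\ \delta+x^{(0)}\ }P^0(-D_v)\xrightarrow{\ \text{minors}\ }\OO .
\end{equation}

Replace $V_j$ by $\V_j$ in \eqref{eq:HB}. The resulting complex represents $\OO_{\ZZ_U}$ in topological $K$-theory with supports.
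Indeed, the transition maps between local gauges are closed, hence locally homotopic to holomorphic chain maps.
So the local comparison maps from a real analytic resolution induce the same map on the cohomology of each fibre.
A partition of unity glues them to a fibrewise quasi-isomorphism.

Now scale $x^{(0)}$ to zero, always taking the minors as second map. The complex stays exact outside $K_1$. Hence
\[
\OO_{\ZZ_U}(D_v)=\bigl(\OO(D_v)-\OO\bigr)-\sum_j\V_j\boxtimes N_j ,
\]
which is the stated formula. Taking Euler characteristics, the length of the fibres is $D_v^2/2+\sum v_jw_j=n(v,w)$.
\end{proof}

\subsubsection{}\label{injective}
\begin{prop}
The map $\Phi$ is injective for sufficiently small $\tau$.
\end{prop}
\begin{proof}
Suppose that along a sequence $\tau\to0$ there are points $t,t'$ of our compact set,
in different orbits, which give the same subscheme $Z$.
Let $x,x'=O(\tau)$ be the corresponding elements. We use the norm with $s=10$.
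Morphisms between the two flat superconnections form a complex with differential
\[
\mathbb{D}g=[\A_\lambda,g]+(x'+\theta)g-(-1)^{\deg g}gx,\qquad\theta=\str(x-x').
\]
Thus $\mathbb{D}=d+O(\tau)$ on $\fa$.
On $S$ this is a complex of fine sheaves.
By the local gauges and the Dolbeault lemma, its cohomology sheaves are $\mathcal{E}xt^j(\mathcal{I}_Z,\mathcal{I}_Z)$,
which vanish for $j<0$.
So the identity of $\mathcal{I}_Z$ lifts to an element $g$ of degree $0$ with $\mathbb{D}g=0$.
Outside $K_1$ we have $x=x'=0$, and therefore $g_\infty=1$ there.

\emph{Step 1: $g$ can be chosen to converge to an element of $G$.}
We have $hd=1$ on $\fa^{-1}=\fb^{-1}$.
Adding a suitable $\mathbb{D}u$ to $g$, we may assume $hg_\fb=0$.
This does not change $g_\infty$ outside $K_1$.
Put $\xi=(1,\pi g_\fb)\in R$.
We have $g_\fb-\pi g_\fb=h(dg)_\fb$.
Also $g_\infty-1$ has compact support, so its norm is bounded by a multiple of the norm of $\db g_\infty=(dg)_\infty$.
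As $\|dg\|=O(\tau)\|g\|$, we get $\|g-\xi\|=O(\tau)\|\xi\|$.

The equation $\pi(\mathbb{D}g)_\fb=0$ now gives
\[
(\pi x'+\pi\theta_\fb)\,\xi-\xi\,\pi x=O(\tau^2)\|\xi\|,\qquad \pi\theta_\fb\in\bM^G .
\]
Divide by $\tau\|\xi\|$ and pass to a subsequence.
By Proposition \ref{kuranishi} (ii), the limit of $\xi/\|\xi\|$ is a nonzero homomorphism between two points of
$\mu^{-1}(\zeta)+\bM^G=\mu^{-1}(\zeta)$.
These are simple, so the limit is invertible.
Its first component is $\lim\|\xi\|^{-1}$.
Hence $\xi$ converges in $G$, and $g-\xi=O(\tau)$.

\emph{Step 2: $g$ can be replaced by an element of $G$.}
For $u\in\fb^{-1}$ set $\tilde g=(g+\mathbb{D}u)/(g+\mathbb{D}u)_\infty$.
On the unit ball, $u\mapsto h\tilde g_\fb$ is holomorphic and differs from the identity by $O(\tau)$.
So it has a zero $u=O(\tau)$.
For this $u$ write $\tilde g=\tilde\xi+\eta$, with $\tilde\xi=(1,\pi\tilde g_\fb)$.
Then $\tilde\xi$ converges in $G$, and $\eta\in\fb$ satisfies $h\eta=\pi\eta=0$.
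For some scalar form $\tilde\theta$ we have
\[
[\A_\lambda,\eta]+(x'\tilde\xi-\tilde\xi x)+(x'\eta-\eta x)+\tilde\theta\tilde g=0 .
\]
The first two terms lie in $\fb$, so the $\infty$-entry gives $\|\tilde\theta\|=O(\tau)\|\eta\|$.
The second term is killed by $h$, because $h$ is a bimodule map and $hx=hx'=0$.
Applying $h$ to the $\fb$-component we get $\|\eta\|=\|hd\eta\|=O(\tau)\|\eta\|$.
So $\eta=0$, $\tilde\theta=0$ and $x'=\tilde\xi x\tilde\xi^{-1}$.

Applying $\pi$ gives $\psi_\lambda(\tau t')=\psi_\lambda(\tau\,\tilde\xi\cdot t)$.
Both arguments lie in $B$ for small $\tau$. Hence $t'=\tilde\xi\cdot t$, a contradiction.
\end{proof}

\subsection{The embedding}\label{embedding}

\begin{thm}
Let $U\subset\M^\zeta(v,w)$ be a relatively compact open set, and let $n=n(v,w)$.
For all sufficiently small $\tau>0$, the map $\Phi\colon U\to S_{\tau^2\zeta}^{[n]}$ is a holomorphic open embedding
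which preserves the symplectic forms up to a constant factor.
In particular, for all sufficiently small $\tau>0$ there is a smooth open embedding
\[
\iota\colon\M(v,w)\hookrightarrow S_{\tau^2\zeta}^{[n]}\quad\text{with}\quad(\iota\times\mathrm{id})^*F_v=\sum_j\V_j\boxtimes N_j .
\]
\end{thm}
\begin{proof}
An injective holomorphic map between manifolds of the same dimension is an open embedding.
The symplectic form of the Hilbert scheme is Mukai's trace pairing on the traceless part of
$\Ext^1(\mathcal{I}_Z,\mathcal{I}_Z)$ (\cite{Mu}).
Derivatives of $x^\circ$ represent the Kodaira-Spencer classes,
and $\sigma$ and $\sigma_\lambda$ have the same product with a $(0,2)$-form.
So the assertion on the forms is Proposition \ref{kuranishi} (iii).

A smooth affine variety is diffeomorphic to its intersection with a large ball, by a map isotopic to the identity.
Take this intersection as $U$, and use \ref{affine} and Proposition \ref{map}.
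\end{proof}

\begin{cor}
The map $\iota^*\colon H^*(S_\lambda^{[n]},\Z)\to H^*(\M(v,w),\Z)$ is surjective.
\end{cor}
\begin{proof}
Let $\Sigma_i$ be a cotangent fibre over a point of $\Delta_i$. Then $\chi(N_j\otimes\OO_{\Sigma_i})=\delta_{ij}$.
So the pushforward of $F_v\otimes\OO_{\Sigma_i}$ to $S_\lambda^{[n]}$ restricts to $\V_i$.
The Chern classes of the $\V_i$ generate $H^*(\M(v,w),\Z)$ by \cite[Theorem 1.1]{MN}.
\end{proof}

\section{Representations on homology groups}\label{rep}

In this section we compute Nakajima's operators against tautological classes,
and compare the result with Theorem \ref{residue}.

\subsection{Representation of the Kac-Moody algebra}\label{hecke}

Let $i$ be a vertex without loops.
The \textbf{Hecke correspondence} in $\M(v,w)\times\M(v+\mathbf{e}_i,w)$ consists of the pairs
whose first member is a quotient of the second.
It is smooth of half dimension and proper over both factors
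(\cite[\S5]{N2}; loops at other vertices do not affect the proof).
Pullback and pushforward along it define
\[
\mathsf{H}_i^\pm\colon H_*(\M(v,w))\to H_*(\M(v\mp\mathbf{e}_i,w)).
\]
With signs attached to the orientation of the quiver, Nakajima's operators are
\[
e_i=(-1)^{u_i}\varepsilon_i(v)\,\mathsf{H}_i^+,\qquad f_i=\varepsilon_i(v)\,\mathsf{H}_i^-,\qquad h_i=u_i .
\]
On each quiver variety put $F=\sum_j\V_j\boxtimes N_j$. Then $\CC_i(F)=W_i-\sum_jc_{ij}\V_j$.

\begin{lem}
For $a\in H_*(\M(v,w))$ we have
\begin{align*}
\langle\phi(F),\mathsf{H}_i^-a\rangle&=\Res_z\bigl\langle\phi(F+e^zN_i)\,c_z(\CC_i(F))^{-1},a\bigr\rangle,\\
\langle\phi(F),\mathsf{H}_i^+a\rangle&=(-1)^{u_i-1}\Res_z\bigl\langle\phi(F-e^zN_i)\,c_z(\CC_i(F)),a\bigr\rangle .
\end{align*}
\end{lem}
\begin{proof}
By stability the map $W_i\oplus\bigoplus_{\mathrm{in}(h)=i}\V_{\mathrm{out}(h)}\to\V_i$ is surjective.
Let $\mathcal{K}$ be its kernel.
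The outgoing arrows give a map $\V_i\to\mathcal{K}$ by the equation $\mu=0$, and $\CC_i(F)=\mathcal{K}-\V_i$.

An extension of the representation by a line $\mathcal{L}$ at $i$ is a quotient line $\mathcal{K}\to\mathcal{L}$ which kills $\V_i$.
So the correspondence defining $\mathsf{H}_i^-$ is the zero scheme of a section of $\V_i^*\otimes\mathcal{L}$
on the bundle of quotient lines of $\mathcal{K}$.
It has the expected dimension, so its class is $c_z(\V_i)$, where $z=c_1(\mathcal{L})$.
The pushforward from this projective bundle is $\Res_z(\,\cdot\,/c_z(\mathcal{K}))$. This gives the first formula.

The correspondence defining $\mathsf{H}_i^+$ is the zero scheme of $\mathcal{L}\to\mathcal{K}$
on the bundle of lines $\mathcal{L}\subset\V_i$.
Its class is $(-1)^{u_i+v_i}c_z(\mathcal{K})$, and the pushforward is $(-1)^{v_i-1}\Res_z(\,\cdot\,/c_z(\V_i))$.
This gives the second formula.
Both arguments apply also when the correspondence is empty.
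\end{proof}

\subsection{Main theorem}\label{main}

The embeddings of Theorem \ref{embedding} and the identification in \ref{fock} give a map
\[
\iota_*\colon\bigoplus_vH_*(\M(v,w))\longrightarrow\bigoplus_vH_*\bigl(S^{[n(v,w)]}\bigr)\otimes[v]\ \subset\ \mathbb{V}_w .
\]

\begin{thm}
For every quiver and every $w$, the map $\iota_*$ is injective and does not depend on the choices made in \S\ref{quiver}.
At every vertex without loops it intertwines Nakajima's operators $e_i,f_i,h_i$
with the Frenkel-Kac operators of \ref{operators}.

If the quiver has no loops, $\iota_*$ identifies the irreducible representation
$\bigoplus_vH_{2n(v,w)}(\M(v,w))$ of highest weight $w$ with the submodule of $\mathbb{V}_w$ generated by $1\otimes[0]$.
\end{thm}
\begin{proof}
Injectivity follows from Corollary \ref{embedding}.
By Theorem \ref{embedding} we have $\langle\phi(F_v),\iota_*a\rangle=\langle\phi(F),a\rangle$ for all $\phi$.
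These numbers determine $\iota_*a$ by Proposition \ref{separate}.

By Theorem \ref{residue} and Lemma \ref{hecke}, the two sides of each of the equations
\[
\iota_*\mathsf{H}_i^-a=\Gamma^-_{i,u_i-1}\,\iota_*a,\qquad
\iota_*\mathsf{H}_i^+a=(-1)^{u_i-1}\Gamma^+_{i,-u_i-1}\,\iota_*a
\]
have the same pairing with every tautological class.
They lie in the homology of the same Hilbert scheme, since $n(v\pm\mathbf{e}_i,w)=n(v,w)\pm u_i-1$.
So the equations hold by Proposition \ref{separate}.
Inserting the signs, we see that $\iota_*$ commutes with $e_i$ and $f_i$.
The last assertion follows because the middle homology is the irreducible module generated by the class of
the point $\M(0,w)$ (\cite[Theorem 10.2]{N2}).
\end{proof}

\begin{thebibliography}{dCM}
\bibitem[AS]{AS} E. Arbarello and G. Sacc\`a, \emph{Singularities of moduli spaces of sheaves on K3 surfaces and Nakajima quiver varieties}, arXiv:1505.00759.
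\bibitem[Ba]{Ba} M. Ballandras, \emph{Trivializations of moment maps}, Ann. Inst. Fourier \textbf{72} (2022).
\bibitem[BK]{BK} R. Bezrukavnikov and M. Kapranov, \emph{Microlocal sheaves and quiver varieties}, arXiv:1506.07050.
\bibitem[Bl]{Bl} J. Block, \emph{Duality and equivalence of module categories in noncommutative geometry}, CRM Proc. Lecture Notes \textbf{50} (2010).
\bibitem[CL]{CL} S. Cautis and A. Licata, \emph{Vertex operators and 2-representations of quantum affine algebras}, arXiv:1112.6189.
\bibitem[dCM]{dCM} M. A. de Cataldo and L. Migliorini, \emph{The Douady space of a complex surface}, Adv. Math. \textbf{151} (2000).
\bibitem[D]{D} S. DeHority, \emph{Affinizations of Lorentzian Kac-Moody algebras and Hilbert schemes of points on K3 surfaces}, preprint.
\bibitem[F]{F} I. B. Frenkel, \emph{Representations of Kac-Moody algebras and dual resonance models}, Lectures in Appl. Math. \textbf{21} (1985).
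\bibitem[FK]{FK} I. B. Frenkel and V. G. Kac, \emph{Basic representations of affine Lie algebras and dual resonance models}, Invent. Math. \textbf{62} (1980).
\bibitem[G]{G} I. Grojnowski, \emph{Instantons and affine algebras I: the Hilbert scheme and vertex operators}, Math. Res. Lett. \textbf{3} (1996).
\bibitem[HLT]{HLT} J. Hu, S.-C. Lau and J. Tan, \emph{Mirror construction for Nakajima quiver varieties}, arXiv:2404.16172.
\bibitem[K]{K} V. G. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.
\bibitem[LQW]{LQW} W.-P. Li, Z. Qin and W. Wang, \emph{Vertex algebras and the cohomology ring structure of Hilbert schemes of points on surfaces}, Math. Ann. \textbf{324} (2002).
\bibitem[M]{M} C. Manolescu, \emph{Nilpotent slices, Hilbert schemes, and the Jones polynomial}, Duke Math. J. \textbf{132} (2006).
\bibitem[MN]{MN} K. McGerty and T. Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. \textbf{212} (2018).
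\bibitem[Mu]{Mu} S. Mukai, \emph{Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}, Invent. Math. \textbf{77} (1984).
\bibitem[Ng]{Ng} K. Nagao, \emph{Quiver varieties and Frenkel-Kac construction}, J. Algebra \textbf{321} (2009).
\bibitem[N1]{N1} H. Nakajima, \emph{Instantons on ALE spaces, quiver varieties, and Kac-Moody algebras}, Duke Math. J. \textbf{76} (1994).
\bibitem[N2]{N2} H. Nakajima, \emph{Quiver varieties and Kac-Moody algebras}, Duke Math. J. \textbf{91} (1998).
\bibitem[N3]{N3} H. Nakajima, \emph{Heisenberg algebra and Hilbert schemes of points on projective surfaces}, Ann. of Math. \textbf{145} (1997).
\bibitem[N4]{N4} H. Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces}, Amer. Math. Soc., 1999.
\bibitem[Ne]{Ne} A. Negu\c{t}, \emph{Shuffle algebras associated to surfaces}, Selecta Math. \textbf{25} (2019).
\bibitem[QW]{QW} Z. Qin and W. Wang, \emph{Hilbert schemes of points on the minimal resolution and soliton equations}, Contemp. Math. \textbf{442} (2007).
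\bibitem[V]{V} E. Vasserot, \emph{Sur l'anneau de cohomologie du sch\'ema de Hilbert de $\C^2$}, C. R. Acad. Sci. Paris \textbf{332} (2001).
\end{thebibliography}
\end{document}
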